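\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\mA}{{\mathbb A}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mG}{{\mathbb G}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\bD}{{\bf D}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cG}{{\mathscr G}}
\newcommand{\cH}{{\mathscr H}}
\newcommand{\cL}{{\mathscr L}}
\newcommand{\cM}{{\mathscr M}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cV}{{\mathscr V}}
\newcommand{\co}{{\mathscr O}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\rD}{{\rm D}}
\newcommand{\rH}{{\rm H}}
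\newcommand{\rR}{{\rm R}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\CC}{{\rm CC}}
\newcommand{\vc}{{\rm SS}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\oF}{\overline{F}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\dV}{\check{V}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[From traits to characteristic cycles]
{$\ell$-adic microlocal analysis along arcs\\
From traits to characteristic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the characteristic cycle of an arbitrary constructible \'etale sheaf on a
smooth variety of characteristic $p>0$, in every codimension, as a finite sum of
contributions of divisorial valuations. The contribution of a valuation is read off
from the microlocalization that Abbes and Saito introduced for a trait. The supports
that occur are cosets of unipotent groups, and their weights come from Serre duality.
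Neither a cleanliness hypothesis nor resolution of singularities is needed. We deduce
that a covector lies in the singular support if and only if it is detected by the
microlocalization along some formal arc.
\end{abstract}

\keywords{Wild ramification, characteristic cycle, singular support, dilatation,
nearby cycles, Fourier transform, divisorial valuation.}
\subjclass[2020]{primary 14F20, secondary 11S15}

\maketitle

\section{Introduction}

Abbes and Saito \cite{as} proposed to construct the characteristic variety of an
$\ell$-adic sheaf in characteristic $p>0$ on the model of the microlocal analysis of
Kashiwara and Schapira \cite{ks}, and they did so at the generic point of a divisor.
As Verdier's specialization \cite{verdier} does not see wild ramification, they dilate
the diagonal to a thickness adapted to the slope of the sheaf, take nearby cycles, and
apply the Fourier transform. Their {\em isogeny conjecture}, that the resulting support
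is finite and avoids the origin, has since been proved \cite{s09,as11,s17}. The singular
support $\vc(\cF)$ and the characteristic cycle $\CC(\cF)$ were later constructed in all
dimensions by Beilinson \cite{bei} and Saito \cite{cc} along different lines, through
local acyclicity and the Milnor formula. Abe \cite{abe} gave another construction of the
cycle, and Saito, Xiong and Yang \cite{sxy} have recently recovered $\vc(\cF)$ and the
cohomology class of $\CC(\cF)$ from $\mu{\mathscr Hom}(\cF,\cF)$.

These constructions leave open the problem of {\em computing} the cycle from the
ramification of the sheaf. Saito solved it where the ramification is strongly
non-degenerate (\cite{cc} 7.14), which is the case outside a closed subset of codimension
at least two. On that subset, the computations of this kind known to us concern rank one.
Yatagawa treats surfaces \cite{y1}, using Kato's resolution of non-clean points
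\cite{kato}, and clean ramification in codimension two \cite{y2}. In general, wild
ramification is known to determine the cycle \cite{sy,hk}, but those results give no
formula.

In this article we give a formula for every constructible complex $\cF$ on a smooth
variety $X$ of dimension $n$ over an algebraically closed field $k$. Instead of blowing
up $X$ to improve the ramification, we keep $X$ fixed and let the trait vary. The
construction of \cite{as} makes sense for any morphism $a$ from the spectrum of a
valuation ring to $X$ and any non-zero element $t$ of the maximal ideal. In coordinates,
one takes the nearby cycles of $h\mapsto\cF(a+th)$ and then the Fourier transform. The
result is a complex $\mu_{a,t}(\cF)$ on the cotangent space of $X$ at the center of $a$.

Let $K$ be an algebraic closure of $k(t)$ with a $t$-adic valuation. A divisorial
valuation $v$ of $K(X)$ gives such a complex $\mu_v(\cF)$. We call $v$ {\em stable} if it
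is invariant under translations of size $t$. The tangent space then acts on the residue
field of $v$, and the stabilizer has an annihilator $A_v$ in the cotangent space. This is
a unipotent group, not always a linear subspace. Our counterpart of the isogeny conjecture
\eqref{isog} says that {\em each component $Z$ of the support of $\mu_v(\cF)$ sweeps out
a variety $C_Z\subset T^*X$ of dimension at most $n$, that equality occurs for only
finitely many pairs $(v,Z)$, and that $Z$ is then a coset of $A_v$}. Our main result
\eqref{main} is the equality
\[
\CC(\cF)=\sum_{(v,Z)}\rk(Z)\,\delta(v,Z)\,[C_Z],
\]
where the sum runs over these pairs, $\rk(Z)$ is the signed rank of $\mu_v(\cF)$ along
$Z$, and $\delta(v,Z)$ is an explicit ratio of degrees of field extensions. It gives a
formula of Grothendieck--Ogg--Shafarevich type with no hypothesis on the ramification
\eqref{gos}. It also gives a valuative criterion \eqref{arcs}: {\em a covector $\xi$ lies
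in $\vc(\cF)$ if and only if $\mu_{a,\pi^r}(\cF)_\xi\neq0$ for some $a\in X(k[[\pi]])$ and
some integer $r\geq1$}.

The terms with $A_v=0$ have the shape of Saito's formula, now attached to divisors
{\em over} $X$ \eqref{trait}. At the other extreme, the term given by a constant arc is
the one that Verdier's specialization computes. The intermediate terms cannot be omitted,
even for the constant sheaf on a plane curve \eqref{cusp}. Our proof does not produce the
finite set of valuations effectively, and when $A_v\neq0$ the rank $\rk(Z)$ involves
nearby cycles that need not be locally constant.

The proof has two steps. When the supports are finite, we evaluate one cohomology class on
two families of slices \eqref{index}. The class is modelled on those of
\cite{ks,as07,sxy}, but lives on a modification of an integral model of $X_K$. We then
reduce to that case by twisting the Fourier transform of the sheaf by an Artin--Schreier
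sheaf with an infinitesimal pole. This breaks each coset into finitely many points, and
the weights appear when these are counted. We use the theorems of Beilinson and Saito
recalled in \eqref{recall}, Laumon's local Fourier transform \cite{laumon}, and nearby
cycles over general bases \cite{org,lz,hs}.

The first part of the article concerns valuations and involves no sheaves. In the second,
the functors are introduced in Section \ref{Smicro}. The results are stated in Section
\ref{Sstate} and proved in Sections \ref{Sisog} to \ref{Sarcs}. The last section rewrites
the formula in the language of \cite{as} and gives examples.

\part{Arcs and valuations}

\section{Virtual degrees and vector groups}

\subsection{}\label{deg}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$. All fields,
except coefficient fields, contain $k$, and transcendence degrees are over $k$ unless
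otherwise stated. Let $L,L'$ be finitely generated extensions of $k$ inside an
algebraically closed field, with the same algebraic closure. Their {\em virtual degree} is
\[
[L:L']=[LL':L']/[LL':L]\in\mQ_{>0}.
\]
It satisfies $[L:L'']=[L:L'][L':L'']$, and it does not change if the same indeterminates
are adjoined to $L$ and $L'$. The same definition applies over any base field. Let $k_1$
be the algebraic closure of $k(u)$, for a finite family $u$, and let $y,y'$ be finite
transcendence bases of one extension of $k_1$. Descending the locus of $(y,y')$ to a
finite extension of $k(u)$ gives
\begin{equation}\label{deg1}
[k(u,y):k(u,y')]=[k_1(y):k_1(y')].
\end{equation}

\subsection{}\label{serre}
We recall Serre duality for vector groups over an algebraically closed field $\kappa$.
A homomorphism $\varphi\colon\mG_a^m\to\mG_a^n$ has the form
$\varphi(\eta)=\sum_j\varphi_j\eta^{p^j}$, where the $\varphi_j$ are matrices and powers
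are taken coordinatewise. Its adjoint
\[
\varphi^*(h)=\sum_j({}^t\varphi_jh)^{1/p^j}
\]
is a homomorphism between the perfections, on which $h\cdot\varphi(\eta)$ and
$\varphi^*(h)\cdot\eta$ have the same Artin--Schreier class. An automorphism $\theta$ of
$\mG_a^m$ is a product of elementary and diagonal matrices over the Euclidean ring of
additive polynomials. Hence $[\kappa(\theta^*(w)):\kappa(w)]=1$ for indeterminates $w$.

Subgroups are closed and reduced. A connected subgroup $A\subset\mG_a^n$ is a direct factor
and admits a {\em parametrization}, that is, an isomorphism $\varphi\colon\mG_a^m\to A$
(\cite{cgp} B.1). Then $\varphi_0$ is injective and $\varphi^*$ is split surjective. The
kernel $A^\perp$ of $\varphi^*$ is connected of dimension $n-m$, and $A\mapsto A^\perp$ is
an involution on the set of connected subgroups.

\begin{lem}\label{kernel}
Let $Z\subset\mG_{a,\kappa}^n$ be an integral closed subscheme, $\xi_1\in Z(\kappa)$, and
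$A$ the connected subgroup generated by $Z-\xi_1$. Let $\varphi$ be a parametrization of
$A$, and write the points of $Z$ as $\xi_1+\varphi(\eta)$. Then the homomorphism
$\kappa^m\to\rH^1(\kappa(Z),\mF_p)$, $w\mapsto w\cdot\eta$, has finite kernel.
\end{lem}

For large $N$, the sum map $(Z-\xi_1)^N\to A$ is dominant. If $w$ is in the kernel, then
$w\cdot\eta$ is killed by $\rH^1(\kappa(A),\mF_p)\to\rH^1(\kappa(Z^N),\mF_p)$. This map has
finite kernel, since the field extension is finitely generated. Finally, a non-zero linear
form on $\mA^m$ has a non-zero class, because it has a simple pole at infinity.

\section{Stable valuations}

\subsection{}\label{val}
A {\em valued field} is an algebraically closed field $\Omega$ with a valuation of finite
rank that is trivial on $k$. We write $\co_\Omega$, $\fm_\Omega$ and $\tO$ for its valuation
ring, maximal ideal and residue field. A {\em Gauss vector} over $\Omega$ is a tuple of
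integral elements of a valued extension whose residues are algebraically independent over
$\tO$. We enlarge $\Omega$ freely to contain such vectors, and we often use the same letter
for an integral element and its residue. We let $K$ be an algebraic closure of $k(t)$, with
an extension of the $t$-adic valuation.

Let $X$ be a smooth connected separated $k$-variety of dimension $n\geq 1$, and $K_*$ a valued
field with residue field $k$. A valuation $v$ of $K_*(X)$ extending that of $K_*$ is
{\em divisorial} if it has a center on $X_{\co_{K_*}}$ and its residue field $F_v$ has
transcendence degree $n$. Then $F_v$ is finitely generated over $k$, and $v$ has the same
value group as $K_*$. The {\em generalized stability theorem} (\cite{kuhlmann} 1.1) says
that a valued function field over $K_*$ whose residue field has the same transcendence
degree is defectless. So the local degrees of its finite extensions are the residue degrees.

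\begin{lem}\label{model}
Let $\cV$ be a finite set of divisorial valuations of $K_*(\mA^n)$, and put $\co=\co_{K_*}$.
There is an integral scheme $Y$ and a proper morphism $\beta\colon Y\to\mA^n_\co$, which is
an isomorphism over $K_*$, such that for each $v\in\cV$ the valuation ring $\co_v$ is the
local ring of $Y$ at a point where $Y$ is smooth over $\co$.
\end{lem}

Lift a separating transcendence basis of $F_v$ to a family $z$ in $\co_v$. By the stability
theorem, $v$ is unramified over the Gauss valuation of $K_*(z)$. So $\co_v$ is essentially
\'etale over $\co[z]$. In particular it is a localization of $\co[y,f_1/f_0,\dots,f_N/f_0]$,
where $y$ denotes the coordinates of $\mA^n$ and $f_i\in\co[y]$. Choose $c\in\co$ with
$|c|=|f_0|_v$, and blow up the product over $v$ of the ideals $(f_0,\dots,f_N,c)$. The
result is flat and of finite type over $\co$, hence of finite presentation, and it has the
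required local rings.

\subsection{}\label{arc}
An {\em arc} consists of a valued field $\Omega$, a point $a\in X(\co_\Omega)$ and a non-zero
$t\in\fm_\Omega$. Its {\em center} is the reduction $x\in X(\tO)$ of $a$. If $\Omega$ is
given as an extension of $K$, then $t$ is always the element $t$ of $K$.

Let $X_{a,t}$ be the dilatation of $X_{\co_\Omega}$ along the section $a$ with thickness $(t)$
(\cite{as} 3.1). It is obtained by adjoining $f/t$ for the functions $f$ vanishing on $a$.
It is smooth over $\co_\Omega$, its generic fiber is $X_\Omega$, and $t$ identifies its
reduction modulo $t$ with the pull-back of the tangent bundle. If $y$ are \'etale
coordinates near $x$, then $h=(y-y(a))/t$ are \'etale coordinates along the closed fiber.
For $b\in\co_\Omega^n$, we denote by $a+tb$ the arc with center $x$ and coordinates
$y(a)+tb$. It has the same dilatation as $a$.

If $\Omega$ extends $K_*$ and $a$ is dominant onto $X_{K_*}$, the {\em type} of $a$ over
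$K_*$ is the valuation it induces on $K_*(X)$. A divisorial valuation $v$ is the type of a
tautological arc $a_v$ over an algebraic closure $\Omega_v$ of $K_*(X)$. We write $\oF_v$ for
the residue field of $\Omega_v$ and $x_v$ for the center of $a_v$. Every arc of type $v$ is a
base change of $a_v$.

\begin{defi}\label{stable}
A divisorial valuation $v$ of $K(X)$ is {\em stable} if $a_v+th$ has type $v$ when $h$ is a
Gauss vector over $\Omega_v$.
\end{defi}

The type of $a+th$ is the valuation defined by the closed fiber of $X_{a,t}$, so it does not
depend on coordinates. For any arc $a$ over an extension of $K$, this type is stable as soon
as it is divisorial, because the sum of two independent Gauss vectors is a Gauss vector.

\subsection{}\label{action}
Shrink $X$ around the center of $v$ so that it is affine and has \'etale coordinates, with
Hasse derivatives $\partial_I$. By Taylor's formula, $v$ is stable if and only if
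\[
|t^{|I|}\partial_If|_v\leq|f|_v\qquad\text{for all }f\in K[X]\text{ and all }I.
\]
Assume this. Let $R_v\subset F_v$ be the ring of residues of the $f\in K[X]$ with
$|f|_v\leq1$. Its fraction field is $F_v$. The finite sums
\[
\overline f\mapsto\sum_I\overline{t^{|I|}\partial_If}\;h^I
\]
define an algebraic action of $T=\mG_a^n$ on $\Spec(R_v)$, which we write additively. Choose
a finitely generated $T$-stable subalgebra of $R_v$ with fraction field $F_v$ that contains
the image of $k[X]$, and let $E_v$ be its spectrum. The map $E_v\to X$ is $T$-invariant.

An arc $a$ of type $v$ has a {\em residual point} $e(a)\in E_v(\tO)$, which is generic over
$k$. Let $b\in\co_\Omega^n$. Taylor's formula, applied to the $f$ with $|f|_v=1$, gives:
\begin{equation}\label{move}
\text{if $e(a)+b$ is generic over $k$, then $a+tb$ has type $v$ and $e(a+tb)=e(a)+b$.}
\end{equation}

\subsection{}\label{orbit}
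Put $e=e(a_v)$, and let $m$ be the dimension of its orbit. Let $k_v\subset\oF_v$ be the
algebraic closure of $F_v^T$. By Rosenlicht's theorem on generic quotients \cite{ros},
$\td k_v=n-m$, and $k_v$ is the smallest algebraically closed field over which the orbit is
defined. Choose a $k_v$-point $e_1$ of the orbit. As $T$ is commutative, $e$ and $e_1$ have
the same stabilizer $H$, which is therefore defined over $k_v$. Put
\[
A_v=(H^\circ)^\perp,
\]
and choose a parametrization $\varphi\colon\mG_a^m\to A_v$ over $k_v$.

Write $e=e_1+h_1$ with $h_1\in\oF_v^n$, and put $w=\varphi^*(h_1)$. On perfections, the
orbit map factors through $\varphi^*$. Hence $F_v$ is contained in the perfect closure $P_v$
of $k_v(w)$. If $u$ is a transcendence basis of $k_v$, then $(u,w)$ is one of $\oF_v$. Thus
$u$ parametrizes the orbits, and $w$ is a coordinate along them.

\begin{lem}\label{samedeg}
Let $k'$ be an algebraic closure of $k(\eps)$ with an $\eps$-adic valuation. Equip the free
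compositum $k'P_v$ with the extension of this valuation that is trivial on $k_v$ and makes
$\eps w$ a Gauss vector over $k'k_v$. Let $\overline w$ be the residue of $\eps w$, and $F'_v$
the residue field of the subfield $k'F_v=k'(E_v)$. Then
\[
[F'_v:k(u,\overline w)]=[F_v:k(u,w)].
\]
\end{lem}

Let $\tau$ be an automorphism of $\oF_v$ over $F_v$. It preserves $k_v$, the orbit, $H$ and
$A_v$. So $\tau(\varphi)=\varphi\theta$ for an automorphism $\theta$ of $\mG_a^m$ over $k_v$, and
$\tau(h_1)-h_1\in k_v^n+H(\oF_v)$. The group $\varphi^*(H)$ is finite and defined over $k_v$.
Therefore $\tau(w)=\theta^*(w)+c$ with $c\in k_v^m$. It follows that $P_v$ is normal over $F_v$.
Moreover $\eps\tau(w)$ is integral with residue ${}^t\theta_0\overline w$, and $\theta_0$ is
invertible. So $\tau$ preserves the valuation of $k'P_v$, which is thus the only extension of
its restriction to $k'F_v$.

The valuation is likewise the only extension of its restriction to $k'(u,w)$. Put
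$L=F_v(u,w)$, and let $L'$ be the residue field of $k'L$. The stability theorem gives
$[L':F'_v]=[L:F_v]$ and $[L':k(u,\overline w)]=[L:k(u,w)]$, and the lemma follows.

\subsection{}\label{thick}
Let $K'$ be an algebraic closure of $K(\eps)$. Give it first a {\em coarse} valuation for
which $\eps$ is a Gauss element over $K$; the residue field is $k'$. Composing with the
valuation of $k'$ makes $K'$ a valued extension of $K$ of rank two, with residue field $k$.
Every valued extension $\Omega$ of $K'$ has a coarse valuation, with ring $\co_\Omega[1/\eps]$.
Its coarse residue field $\Omega^\flat$ is a valued extension of $k'$ with residue field $\tO$.

Let $a$ be an arc over $\Omega$ whose coarse type over $K$ is $v$ and whose residual point is
generic over $k'$. By the stability theorem, each finite-dimensional $K$-subspace of $K'$ has
a basis $(c_i)$ with $k$-linearly independent coarse residues. For $f_i\in K[X]$, the coarse
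absolute value of $\sum c_if_i(a)$ is then $\max|f_i|_v$. So the coarse valuation induced on
$K'(X)$ depends only on $v$, and its residue field is $k'(E_v)$. We call its composite $v'$
with the valuation of \ref{samedeg} the {\em thickening} of $v$. It is a divisorial valuation
of $K'(X)$ with residue field $F'_v$.

By construction, $a$ has type $v'$ over $K'$ in the following situation: $k_v$ is embedded in
$\Omega^\flat$ as a trivially valued subfield, $a$ has coarse type $v$ with residual point
$e_1+b$, and $\eps\varphi^*(b)$ is integral with residue algebraically independent over $k_v$.

\part{Microlocal analysis along arcs}

\section{Notation and conventions}

\subsection{}
Let $\Lambda$ be a finite field of characteristic $\ell\neq p$ with a non-trivial character
$\psi\colon\mF_p\to\Lambda^\times$. We write $\bD(Y)$ for the category of constructible
complexes of $\Lambda$-modules of finite tor-dimension on $Y$, $\rD$ for Verdier duality,
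$\cL(f)$ for the Artin--Schreier sheaf of a function $f$, and $\chi$ for the Euler
characteristic of a perfect complex. Tate twists are omitted. The support of a complex is the
closure of the set where its stalks are non-zero. We abbreviate universally locally acyclic
to ULA. The Fourier transform from $V=\mA^n$ to its dual $\dV$ is
\[
\fF(\cN)=\rR\pr_{2!}(\pr_1^*\cN\otimes\cL(-h\cdot\xi))[n].
\]
It is an equivalence, and it is exact for the perverse $t$-structures \cite{laumon}.

\subsection{}\label{recall}
Let $\cF\in\bD(X)$. We use the following results of \cite{bei} and \cite{cc}. The singular
support $\vc(\cF)\subset T^*X$ is a closed cone of pure dimension $n$, and it is the union of
the singular supports of the perverse cohomology sheaves. Let $X'\to X$ be smooth and let
$f\colon X'\to Y$ be a morphism to a smooth variety. If no non-zero covector of $Y$ pulls back
into the image of $\vc(\cF)\times_XX'$ in $T^*X'$, then $f$ is ULA for $\cF|_{X'}$.

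The cycle $\CC(\cF)$ is an integral combination of the components of $\vc(\cF)$. It is additive
in $\cF$, and all its coefficients are positive if $\cF$ is perverse. If a function $g$ is such
that $dg$ meets $\vc(\cF)$ over $x$ in an isolated point, the vanishing cycles satisfy the
Milnor formula
\begin{equation}\label{milnor}
-{\rm dimtot}\,\phi_x(\cF,g)=(\CC(\cF),dg)_x.
\end{equation}
Both $\vc$ and $\CC$ commute with \'etale pull-back and with algebraically closed extensions
of $k$.

\section{Nearby cycles}

\subsection{}\label{psi}
Let $\Omega$ be a valued field and $P$ a separated $\co_\Omega$-scheme of finite presentation.
By \cite{hs} 1.7, restriction is an equivalence from ULA complexes on $P$ to $\bD(P_\Omega)$,
and its inverse is the derived direct image. We write $\Psi(\cN)$ for the restriction of the
ULA extension of $\cN$ to the closed fiber. The functor $\Psi$ commutes with extension of
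$\Omega$, proper direct image and duality, and it is perverse exact. For a composite valuation
it is the composite of the two corresponding functors, by uniqueness of the extension. ULA
complexes and their morphisms descend along filtered colimits of base rings (\cite{hs} 1.8).

If $\cM$ is ULA for $f\colon P\to Y$, if $j\colon U\to Y$ is a quasi-compact open immersion,
and if $\cA$ is a complex on $U$ that is bounded below, then
\begin{equation}\label{ula}
\rR j_{P*}(f^*\cA\otimes\cM)\simeq f^*\rR j_*\cA\otimes\cM
\end{equation}
(SGA $4\frac12$, Th.\ finitude, App.\ 2.10; see \cite{lz,hs} for general bases).

\subsection{}\label{kl}
The extension by zero of $\cL(z/s)$ to $\Spec\,k[z,s]$ is ULA over $\Spec\,k[s]$
(\cite{kl} 2.4.4). Let $P\to Y$ be a morphism of $\co_\Omega$-schemes, $s$ a function on $Y$,
and $f$ a function on $P$ defining a smooth morphism $P\to\mA^1_Y$. By \eqref{ula}, for any
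$\cA\in\bD(Y_\Omega)$, the nearby cycles of the extension by zero of $\cA\otimes\cL(f/s)$
vanish where $s=0$. Apply this to $\mP^n\times\dV\to\mP^n$ along the hyperplane at infinity,
and use proper base change. We obtain
\begin{equation}\label{commute}
\Psi\circ\fF\simeq\fF\circ\Psi.
\end{equation}

\begin{lem}\label{phase}
Let $\cF\in\bD(X)$, let $g$ be a function on $X$, and let $t\in\fm_\Omega$ be non-zero. Then
$\Psi(\cF\otimes\cL(\pm g/t))$ is supported on the set of $x$ with $dg(x)\in\vc(\cF)$. At an
isolated point $x$ of this set, its stalk has Euler characteristic $(\CC(\cF),dg)_x$.
\end{lem}

This is a form of Laumon's stationary phase. Where $dg\notin\vc(\cF)$, the map $g$ is ULA, and
the vanishing follows from \eqref{ula} and $\Psi(\cL(\pm z/t))=0$. Let $x$ be an isolated point,
with $g(x)=0$. Let $\cN$ be the direct image of $\cF$ under the map of strict localizations
$X_{(x)}\to\mA^1_{(0)}$. As $g$ is ULA on a punctured neighborhood of $x$, the complex $\cN$ is
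constructible and its formation commutes with every base change (\cite{org} 6.1). So the stalk
in question is $\Psi(\cN\otimes\cL(\pm z/t))_0$.

The cone of the map from the constant complex $\cF_x$ to $\cN$ is the extension by zero of
$\phi_x(\cF,g)$, and constant complexes contribute nothing. The stalk is therefore the local
Fourier transform $\fF^{(0,\infty')}$ of $\phi_x(\cF,g)$, shifted by $[-1]$. The rank of this
transform is the total dimension (\cite{laumon} 2.4.3), and we conclude by \eqref{milnor}.

\begin{lem}\label{spread}
Let $Y$ be an integral flat scheme of finite type over the valuation ring of a valued field.
Let $j\colon U\to Y$ be a dense quasi-compact open immersion, $P\to Y$ a separated morphism of
finite presentation, and $\cM\in\bD(P_U)$ a complex that is ULA over $U$.

{\rm (i)} There are an integral scheme $Y'$, a proper surjective generically finite morphism
$Y'\to Y$, and a finite open covering of $Y'$ over each member of which the pull-back of $\cM$
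extends to a ULA complex.

{\rm (ii)} Suppose that $\rR j_{P*}(\cA\otimes\cM)$ has a non-zero stalk at $z\in P$, for some
$\cA\in\bD(U)$. Then there are a valued field $\Omega$ and $a\in Y(\co_\Omega)$, with generic
point in $U$, such that $\Psi(a^*\cM)$ has a non-zero stalk at a point above $z$.
\end{lem}

This is a variant of Orgogozo's theorem \cite{org}. Let $\Omega$ be an algebraic closure of the
function field of $Y$. Over each valuation ring of $\Omega$ centered on $Y$, the complex $\cM$
has a ULA extension \eqref{psi}. This ring is the filtered colimit of the rings of the affine
neighborhoods of its centers on the possible $Y'$, so the extension descends to one of them.
Quasi-compactness of the Riemann--Zariski space gives (i).

Suppose that the conclusion of (ii) fails. Every point of $Y'$ is the center of a valuation of
$\Omega$, so the extensions in (i) vanish at all points above $z$. By \eqref{ula}, the analogue
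of $\rR j_{P*}(\cA\otimes\cM)$ over each term of the \v Cech nerve of $Y'\to Y$ also vanishes
above $z$. Cohomological descent and proper base change show that the stalk at $z$ is zero.

\section{Specialization and microlocalization along an arc}\label{Smicro}

\subsection{}\label{mu}
Let $(a,t)$ be an arc over $\Omega$ with center $x$, and let $\cG\in\bD(X_\Omega)$. Following
\cite{as} Section 7, we define the {\em specialization} $\nu_{a,t}(\cG)\in\bD(T_xX)$ as the
nearby cycles of $\cG$ on $X_{a,t}$, and the {\em microlocalization} as
\[
\mu_{a,t}(\cG)=\fF(\nu_{a,t}(\cG))\in\bD(T^*_xX).
\]
We usually omit $t$, and we write $\mu_v$ for $\mu_{a_v}$. These functors commute with \'etale
pull-back and with extension of $\Omega$. For $b\in\co_\Omega^n$ and a function $g$ on $X$, we have
\begin{gather}
\mu_{a+tb}(\cG)\simeq\mu_a(\cG)\otimes\cL(b\cdot\xi),\label{transl}\\
\mu_a(\cG\otimes\cL(-g/t))(\xi)\simeq\mu_a(\cG)(\xi+dg(x)).\label{twist}
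\end{gather}
The second formula holds because $g(a+th)/t\equiv g(a)/t+dg(a)\cdot h$ modulo $t$. Suppose that
$t$ lies in the maximal ideal of a coarsening of the valuation, and let $\mu_a^\flat$ be the
microlocalization for that coarsening. By \ref{psi} and \eqref{commute},
\begin{equation}\label{comp}
\mu_a(\cG)\simeq\Psi(\mu_a^\flat(\cG)).
\end{equation}
If $X=V$, let $\widehat\cG$ be the Fourier transform of $h\mapsto\cG(th)$. By \eqref{commute},
\begin{equation}\label{hat}
\mu_a(\cG)\simeq\Psi(\widehat\cG\otimes\cL(a\cdot\xi/t)).
\end{equation}

\begin{lem}\label{affine}
Let $\cF\in\bD(X)$. \'Etale locally on $X$, the direct sum of $\cF$ and a constant complex is the
pull-back of a complex on $V$ by an \'etale morphism.
\end{lem}

Assume that $X$ is affine, and let $x\in X(k)$. Choose generators of $k[X]$ vanishing at $x$, and
let $f\colon X\to V$ be given by $n$ general linear combinations of their monomials of degrees one
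and two. Then $f$ is finite. These monomials span the cotangent space at $x$ and the first jets at
every other point. By a dimension count, $f$ is \'etale along $f^{-1}(0)$, and $\cF$ is locally
constant near the points of $f^{-1}(0)$ other than $x$. The complex $f_*\cF$ has the required
property near $x$.

\begin{prop}\label{incl}
For $\cF\in\bD(X)$ and every arc $(a,t)$, the support of $\mu_{a,t}(\cF)$ maps into $\vc(\cF)$.
\end{prop}

For Verdier's specialization along a smooth subvariety, the corresponding statement is in
\cite{sxy}. Let $(x,\xi)\notin\vc(\cF)$. If $\xi=0$, then $\cF$ vanishes near $x$. Otherwise we may
assume $X=V$, by \ref{affine}. By \eqref{hat} and proper base change, it suffices to show that the
extension by zero of $\cF(y)\otimes\cL((a-y)\cdot\xi'/t)$ to $\mP^n\times\dV$ has no nearby cycles
above $\xi$. At the points with $y\neq x$, including those at infinity, this follows from \ref{kl}
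applied to the projection to $\mP^n$. Near $(x,\xi)$, the map
$(y,\xi')\mapsto(z,\xi')=(y\cdot\xi',\xi')$ is ULA for $\cF$ by \ref{recall}. The Artin--Schreier
factor is the pull-back of $\cL((a\cdot\xi'-z)/t)$, whose nearby cycles vanish. We conclude by
\eqref{ula}.

\section{The isogeny theorem and the characteristic cycle}\label{Sstate}

\begin{teo}\label{isog}
Let $\cG\in\bD(X_K)$. There is a finite set $\cV(\cG)$ of stable valuations with the following
property. Let $a$ be an arc with center $x$ over an extension $\Omega$ of $K$, and let $\xi$ be a
geometric point of the support of $\mu_a(\cG)$. Then $\td k(x,\xi)\leq n$. If equality holds:

{\rm (i)} For a Gauss vector $h$ over $\Omega$, the type $v$ of $a+th$ belongs to $\cV(\cG)$.

{\rm (ii)} View $a+th$ as a base change of $a_v$. Then $k_v$ is contained in $\tO$ and is algebraic
over $k(x,\xi)$.

{\rm (iii)} There is an open neighborhood of $\xi$, defined over $k_v$, in which $\mu_a(\cG)$ is a
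locally constant complex on a coset $Z$ of $A_v$. This coset is defined over $k_v$, and $\xi$ is
generic in $Z$ over $k_v$.
\end{teo}

This theorem is proved in Section \ref{Sisog}.

\subsection{}\label{weight}
Let $v$ be stable. For an irreducible component $Z$ of the support of $\mu_v(\cG)$, let $C_Z$ be the
closure of its image in the $k$-variety $T^*X$. We call $Z$ {\em essential} if $\dim C_Z=n$. In that
case, \ref{isog} shows that $v\in\cV(\cG)$ and that $Z=\xi_1+\varphi(\mG_a^m)$ with $\xi_1\in k_v^n$,
in the notation of \eqref{orbit}. Let $\xi=\xi_1+\varphi(\eta)$ be its generic point. We put
\begin{equation}\label{delta}
\rk(Z)=(-1)^m\chi(\mu_v(\cG)_\xi),\qquad
\delta(v,Z)=[F_v:k(u,w)]\cdot[k(u,\eta):k(x_v,\xi)].
\end{equation}
If $m=0$, then $\delta(v,Z)=[F_v:k(C_Z)]$. In general, it is the degree of $E_v$ over $C_Z$ after the
orbits in $E_v$ have been replaced by their Serre duals.

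By \ref{deg}, $\delta(v,Z)$ does not depend on $u$. Other choices of $e_1$, $h_1$, $\xi_1$ and $\varphi$
change $w$ and $\eta$ by translations over $k_v$, by automorphisms of $\mG_a^m$ or by their adjoints.
This has no effect, by \ref{serre} and \eqref{deg1}. A change of coordinates on $X$ acts on $h$ and
$\xi$ by contragredient matrices over $k(x_v)\subset k_v$, and has no effect either.

\begin{defi}
The {\em characteristic cycle of $\cG$ at $v$} is the $n$-cycle with rational coefficients
\[
\CC_v(\cG)=\sum_{Z\ {\rm essential}}\rk(Z)\,\delta(v,Z)\,[C_Z].
\]
\end{defi}

It vanishes for all but finitely many $v$, and it is effective if $\cG$ is perverse.

\begin{teo}\label{main}
For every $\cF\in\bD(X)$, we have
\[
\CC(\cF)=\sum_v\CC_v(\cF),
\]
where $v$ runs over the stable divisorial valuations of $K(X)$.
\end{teo}

This theorem is proved in Section \ref{Smain}.

\begin{cor}\label{gos}
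If $X$ is projective, then
\[
\chi(X,\cF)=\sum_v\ \sum_{Z\ {\rm essential}}\rk(Z)\,\delta(v,Z)\,(C_Z,T^*_XX)_{T^*X}.
\]
\end{cor}

This follows from \ref{main} and the index formula $\chi(X,\cF)=(\CC(\cF),T^*_XX)$ (\cite{cc} 7.13).

\begin{teo}\label{arcs}
Let $\cF\in\bD(X)$, and let $(x,\xi)$ be a $k$-point of $T^*X$. The following are equivalent:

{\rm (i)} $(x,\xi)\in\vc(\cF)$.

{\rm (ii)} There are $a\in X(k[[\pi]])$ with center $x$ and an integer $r\geq1$ such that the stalk
$\mu_{a,\pi^r}(\cF)_\xi$ is non-zero.
\end{teo}

This theorem is proved in Section \ref{Sarcs}.

\section{Proof of Theorem \ref{isog}}\label{Sisog}

\subsection{}
We may assume that $X$ is affine and has \'etale coordinates. Put $Y=X_{\co_K}$, and let $P$ be the
dilatation of $X\times_kY$ along the diagonal section with thickness $(t)$. Its base change by an arc
$a$ is $X_{a,t}$. Apply \ref{spread}(i) to the pull-back of $\cG$ from the first factor, with $U=Y_K$.
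We obtain $Y'\to Y$. Every arc $a$ lifts to $Y'$, and $\nu_a(\cG)$ is the fiber of a ULA extension at
the center of the lift.

Let $a$ be as in the theorem, and put $\kappa=\tO$ and $\cN=\mu_a(\cG)$. Let $k_1\subset\kappa$ be the
smallest algebraically closed field over which the following are defined: the point $x$, the support
of $\cN$, and the largest open subset of this support on which $\cN$ is locally constant.

Let $\kappa'$ be an algebraic closure of $\kappa(h)$. Lift $a+th$ to $Y'$, with center $y'$, and let
$\kappa_2\subset\kappa'$ be the algebraic closure of $k(y')$. Abhyankar's inequality gives
$\td\kappa_2\leq n$. By \eqref{transl}, both $x$ and $\cN\otimes\cL(h\cdot\xi)$ are defined over
$\kappa_2$. Twisting by $\cL(h\cdot\xi)$ does not change the two subsets just mentioned. Therefore
$k_1\subset\kappa_2$.

\subsection{}
Let $Z$ be a component of the support of $\cN$ containing $\xi$. Let $A$ be the subgroup attached to
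$Z$ in \ref{kernel}, of dimension $d$, and let $\varphi$ be a parametrization of $A$ over $\kappa$. We
claim that $\varphi^*(h)$ is algebraic over $\kappa\kappa_2$.

Let $\tau$ be an automorphism of $\kappa'$ over $\kappa\kappa_2$, and put $b=\tau(h)-h$. Then
$\cN\otimes\cL(b\cdot\xi)\simeq\cN$ over $\kappa'$. Take a non-zero cohomology sheaf of $\cN$ at the
generic point of $Z_{\kappa'}$. It is a Galois representation with finite image, and the character
defined by $\cL(b\cdot\xi)$ must be trivial on its kernel. Only finitely many characters have this
property. By \ref{kernel}, $\varphi^*(b)$ therefore lies in a finite set. So $\varphi^*(h)$ has finitely
many conjugates, which proves the claim.

The $d$ coordinates of $\varphi^*(h)$ are algebraically independent over $\kappa$. Hence
\[
d\leq\td(\kappa\kappa_2/\kappa)\leq\td(\kappa_2/k_1),
\]
and
\begin{equation}\label{chain}
\td k(x,\xi)\leq\td k_1+\dim Z\leq\td k_1+d\leq\td\kappa_2\leq n.
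\end{equation}

\subsection{}
Suppose that equality holds throughout. Then $Z$ is a coset of $A$, the point $\xi$ is generic in $Z$
over $k_1$, and $k_1$ is algebraic over $k(x,\xi)$. Moreover $y'$ is one of the finitely many points of
transcendence degree $n$ in the closed fiber of $Y'$. A valuation centered at $y'$ extends the Gauss
valuation of $K(z)$, where $z$ lifts a transcendence basis of $k(y')$. There are finitely many such
valuations. So the type $v$ of $a+th$ is divisorial, hence stable, and belongs to a finite set that
does not depend on $a$.

It remains to prove that $k_1=k_v$ and $A=A_v$. Replacing $a$ by $a+th$ changes neither $k_1$ nor $Z$,
so we may assume $a=a_v$. Then $\kappa_2$ is the algebraic closure of $k(e+h)$, and $e+h$ has
transcendence degree $d$ over both $\kappa$ and $k_1$. Its locus over $\kappa$ is the closure of the
orbit of $e$. This orbit therefore has dimension $d$ and is defined over $k_1$. As $\td k_1=n-d$, we get
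$k_1=k_v$. Since $\varphi^*(h)$ is algebraic over $\kappa(e+h)$, the map $\varphi^*$ kills $H^\circ$.
Comparing dimensions gives $A^\perp=H^\circ$, that is, $A=A_v$.

\section{An index formula for finite supports}

\subsection{}\label{hyp}
Let $K_*$ be a valued extension of $K$ with residue field $k$, and let $\cG\in\bD(V_{K_*})$. Let $\xi_0$
be a Gauss vector over $K_*$, $\Omega_0$ an algebraic closure of $K_*(\xi_0)$, and $k_0$ its residue
field. On $V_{\Omega_0}$, with coordinates $y$, put
\[
\cG_0=\cG\otimes\cL(-\xi_0\cdot y/t).
\]
We assume the following.

(a) There is a finite set $\cV$ of divisorial valuations of $K_*(V)$ such that, whenever $\mu_a(\cG)$ has
a non-zero stalk at a point of $\dV$ that is generic over $k$, the arc $a$ has type in $\cV$.

(b) For $v\in\cV$, the support $\Sigma_v$ of $\mu_v(\cG)$ is finite.

(c) The support of $\Psi(\cG_0)$ in $V_{k_0}$ is finite.

(d) The complex $\cG$ is {\em liftable}. This means that $\Lambda$ is the residue field of the ring of
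integers $\mathfrak o$ of a finite extension of $\mQ_\ell$ and that, for every $j$, $\cG$ is the reduction
of a constructible complex of $\mathfrak o/\ell^j$-modules of finite tor-dimension.

\begin{prop}\label{index}
Let $C\subset V\times\dV$ be an integral closed $k$-subscheme of dimension $n$ that dominates $\dV$. Under
the hypotheses of \eqref{hyp},
\begin{equation}\label{index1}
\sum_{x:\ (x,\xi_0)\in C(k_0)}\chi(\Psi(\cG_0)_x)=
\sum_{v\in\cV}\sum_\xi\chi(\mu_v(\cG)_\xi)\,[F_v:k(\xi)],
\end{equation}
where $\xi$ runs over the points of $\Sigma_v$ such that $(x_v,\xi)$ is generic in $C$.
\end{prop}

The proof occupies the rest of this section. Every automorphism of $\oF_v$ over $F_v$ lifts to $\Omega_v$.
So $\chi(\mu_v(\cG)_\xi)$ depends only on the closed point $z$ of $\dV_{F_v}$ below $\xi$; we denote it by
$\chi_z$. The points above $z$ contribute
\begin{equation}\label{group}
\chi_z\,[k(z):k(\xi)]/[k(z):F_v]_{\rm insep}
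\end{equation}
to the right side, which therefore lies in $\mZ[1/p]$. It suffices to prove the equality in
$\mathfrak o/\ell^j$ for all $j$.

From now on, $\Lambda$ denotes this ring, and $\cG$ and $\psi$ denote lifts. Supports and Euler
characteristics are unchanged, and \ref{psi}, \ref{kl} and \ref{spread} remain valid. It is enough to prove
\eqref{index1} with the right side multiplied by a constant $c\in\Lambda$ that depends only on $n$,
$\Lambda$ and $\psi$. Indeed, take $\cG=\cL(-\sum y_i^{p+1}/t)$ and let $C$ be given by $\xi_i=-y_i^p$. The
hypotheses hold, with $\cV$ reduced to the Gauss valuation. Both sides equal $(-p)^n$, by \ref{phase} and
\eqref{twist}, and this forces $c=1$.

\subsection{}\label{class}
Over $K_*$, the map $(y,h)\mapsto(y,y+th)$ identifies $V\times\mA^n$ with $V\times V$, and the zero section
$s$ with the diagonal. The identity of $\cG$ and the evaluation map give morphisms
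\[
s_*\Lambda\to\rD\cG\boxtimes\cG\to s_*\Lambda[2n].
\]
Applying $\fF[-n]$ in the variable $h$, we obtain on $V\times\dV$
\begin{equation}\label{maps}
\Lambda\to\cH\to\Lambda[2n],\qquad
\cH=\rD\cG(y)\otimes\widehat\cG(\xi)\otimes\cL(y\cdot\xi/t)[-n].
\end{equation}

Let $\beta\colon Y\to V_{\co_{K_*}}$ be given by \ref{model}, with closed fiber $Y_0$, and take the nearby
cycles of \eqref{maps} on $Y\times\dV$. The complex $\widehat\cG\otimes\cL(y\cdot\xi/t)$ is ULA over
$V_{K_*}$. We apply \ref{spread}(ii), \eqref{hat}, (a) and (b). Over the generic point of $\dV$, the complex
$\Psi(\cH)$ is then supported on the finitely many points $z\in\dV_{F_v}\subset Y_0\times\dV$ that come from
the $\Sigma_v$ and lie over that generic point.

Choose a dense open subset $\dV^\circ\subset\dV$ over which the closures $W_z$ of these points are finite,
disjoint and contained in the smooth locus of $Y\times\dV$, and over which their union $W$ contains the
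support of $\Psi(\cH)$. Then \eqref{maps} defines a class
\[
\gamma\in\rH^{2n}_W(Y_0\times\dV^\circ,\Psi(\Lambda)).
\]
Near $W$ we have $\Psi(\Lambda)=\Lambda$, and $W$ has codimension $n$. By purity, $\gamma=\sum_zc_z[W_z]$
with $c_z\in\Lambda$.

\subsection{}\label{slice1}
We first pull $\gamma$ back to $\dV^\circ_{\oF_v}$. Its coefficient at a point $\xi$ above $z$ is
$c_z[k(z):F_v]_{\rm insep}$. By the base change morphism for nearby cycles, this pull-back is also the class
obtained by restricting \eqref{maps} to the arc $a_v$ and then applying $\Psi$.

Put $\cN(h)=\cG(a_v+th)$. Let $Q$ be its stalk at $0$, and let $\delta_0$ be the skyscraper sheaf at $0$.
Since $a_v$ is dominant, $\cN$ is locally constant near $0$. The restriction of \eqref{maps} is the transform of
\[
\delta_0\to Q^\vee\otimes\cN[2n]\to\delta_0[2n].
\]
These arrows come from the Gysin map $Q\otimes\delta_0[-2n]\to\cN$ and the restriction map
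$\cN\to Q\otimes\delta_0$.

By (b) and Fourier inversion, $\Psi(\cN)=\bigoplus_{\xi\in\Sigma_v}Q_\xi\otimes\cL(h\cdot\xi)$, where the $Q_\xi$
are perfect complexes with $\chi(Q_\xi)=(-1)^n\chi(\mu_v(\cG)_\xi)$. In particular $\Psi(\cN)$ is locally
constant. So the nearby cycles of the two maps above are the Gysin and restriction maps of $\Psi(\cN)$,
composed with morphisms
\[
\rho'\colon Q\to\Psi(\cN)_0=\bigoplus Q_\xi,\qquad\rho\colon\bigoplus Q_\xi\to Q.
\]
We claim that $\rho'\rho={\rm id}$. The morphisms $\rho$ and $\rho'$ can be computed on the strict localization at
the origin of the closed fiber. They are functorial in $\cN$, and they are identities for a constant complex. On
this localization, the constant complex $\Psi(\cN)_0$ maps to the ULA extension of $\cN$, and this map is an
isomorphism on the closed fiber. The claim follows by functoriality.

The coefficient at $\xi$ is the product of ${\rm Tr}(Q\to Q_\xi\to Q)$ with the coefficient obtained in the same
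way from the sheaf $\cL(h\cdot\xi)$. The trace is $\chi(Q_\xi)$, by the claim. The second factor is independent
of $\xi$, by translation. So there is a constant $c$ as above such that
\begin{equation}\label{cz}
c_z\,[k(z):F_v]_{\rm insep}=c\,\chi_z.
\end{equation}

\subsection{}\label{slice2}
We next extend scalars to $\Omega_0$, pull $\gamma$ back to the fiber $Y_{0,k_0}$ above $\xi_0$, and push it to
$V_{k_0}$ by means of $\rR\beta_*\Psi(\Lambda)=\Lambda$. This sends the class of a point in the smooth locus of $Y$
to the class of its image. To see it, lift the point to a section: both classes are specializations of the class
of the generic point of that section. Let $\gamma_x\in\Lambda$ be the coefficient of the resulting class at $x$. Then
\begin{equation}\label{push}
\sum_{x:\ (x,\xi_0)\in C(k_0)}\gamma_x=\sum_zc_z\,[k(z):k(\xi)],
\end{equation}
where $z$ runs over the points above the generic point of $C$. In view of \eqref{group} and \eqref{cz}, it remains
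to prove that $\gamma_x=\chi(\Psi(\cG_0)_x)$.

By proper base change and the base change morphism, we may compute $\gamma_x$ by restricting \eqref{maps} to
$\xi=\xi_0$ and then applying $\Psi$ on $V$. Put $\cN=\rD\cG_0$ and $M=\rR\Gamma(V_{\Omega_0},\cN)$, so that
$M^\vee=\rR\Gamma_c(V_{\Omega_0},\cG_0)$. Twisting $\rD\cG\boxtimes\cG$ by $\cL(-h\cdot\xi_0)$ gives
$\rD\cG_0\boxtimes\cG_0$. Hence the restriction of \eqref{maps} is
\[
\Lambda\to M^\vee\otimes\cN\to\Lambda[2n].
\]
By Poincar\'e duality, the first arrow corresponds to the canonical map $M\to\cN$. The second corresponds to the map
$\cN\to M[2n]$ adjoint to $\rR\Gamma_c(\cN)\to\rR\Gamma(\cN)$.

By (c), $\Psi(\cN)=\rD\Psi(\cG_0)$ has finite support. So $\gamma_x$ is the trace of
\[
M\to\Psi(\cN)_x\simeq\rR\Gamma_x(\Psi(\cN))\to M\otimes\rR\Gamma_x(\Lambda[2n])=M.
\]
Extension by zero to $\mP^n$ and proper base change give a map $\rR\Gamma_x(\Psi(\cN))\to\rR\Gamma_c(\cN)$, functorial
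in $\cN$. For the complex $\Lambda[2n]$, it sends the class of $x$ to the class of trace one. By functoriality, the
last arrow above is the composite
\[
\rR\Gamma_x(\Psi(\cN))\to\rR\Gamma_c(\cN)\to\rR\Gamma(\cN).
\]
Following it by $M\to\Psi(\cN)_x$ gives the canonical isomorphism $\rR\Gamma_x(\Psi(\cN))\to\Psi(\cN)_x$. By cyclicity
of the trace, $\gamma_x=\chi(\Psi(\cN)_x)=\chi(\Psi(\cG_0)_x)$. This proves \ref{index}.

\section{Proof of Theorem \ref{main}}\label{Smain}

\subsection{}\label{reduce}
Each $\CC_v$ is additive in distinguished triangles. Indeed, let $Z$ be essential for one term of a triangle. By
\ref{isog}, it is essential for every term whose microlocalization has a non-zero stalk at the generic point of $Z$.

The sum $\sum_v\CC_v$ commutes with pull-back by an \'etale morphism $X_1\to X$. The divisorial valuations $v_1$ above
$v$ correspond to the points of $X_1\times_X\Spec(F_v)$, which have residue fields $F_{v_1}$. The connected group $T$
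preserves the components of $X_1\times_XE_v$. So $v_1$ is stable if and only if $v$ is, and then it has the same $k_v$,
$A_v$, $w$ and essential components. If $Z$ has images $C\subset T^*X$ and $C_1\subset T^*X_1$, then
\[
\delta(v_1,Z)=\delta(v,Z)\,[F_{v_1}:F_v]/[k(C_1):k(C)].
\]
Fix $v$, $Z$ and $C_1$. The sum of the corresponding degrees $[F_{v_1}:F_v]$ counts the points of $C_1$ above a
geometric generic point of $C$. It therefore equals $[k(C_1):k(C)]$, as required.

For a constant complex, $\mu_a$ is supported at $0$. Only the valuation defined by the closed fiber of $X_{\co_K}$
contributes, and it gives $(-1)^n\chi(\cF_x)[T^*_XX]$. So the theorem holds in this case. By \ref{affine}, we may now
assume $X=V$.

Enlarging $\Lambda$ changes neither side. By additivity, we may assume that $\cF$ is the extension by zero of a locally
constant sheaf on a connected locally closed subvariety. Every modular representation of a finite group is an integral
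combination of reductions of lattices (\cite{serre} Theorem 33). So we may assume that $\cF$ is liftable.

\subsection{}\label{chooseg}
By \ref{incl}, both sides of \ref{main} are combinations of the components of $\vc(\cF)$. Fix a component $C_1$. We claim
that there is a polynomial $g$ over $k$ such that
\[
C=\{(x,\xi-dg(x))\,;\ (x,\xi)\in C_1\}
\]
dominates $\dV$. Choose $(x_1,\xi_1)\in C_1(k)$, and consider the affine space of polynomials of degree at most three with
$dg(x_1)=\xi_1$. For $x\neq x_1$, the map $g\mapsto dg(x)$ is surjective on this space. By a dimension count, $dg$ meets
$C_1$ in a non-empty finite set for general $g$. The map $C\to\dV$ then has a non-empty finite fiber, so it is dominant.

Put $\cG=\cF\otimes\cL(-g/t)$ and define $\cG_0$ as in \eqref{hyp}. Let $m_1$ be the coefficient of $C_1$ in $\CC(\cF)$. Since
$\xi_0$ is generic, $dg+\xi_0$ meets $\vc(\cF)$ in finitely many points, each generic over $k$ in its component. By
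\ref{phase} over the field $k_0$, the complex $\Psi(\cG_0)$ has finite support, and
\[
\sum_{x:\ (x,\xi_0)\in C(k_0)}\chi(\Psi(\cG_0)_x)=m_1\,[k(C):k(\xi)].
\]
By \eqref{twist}, the essential components for $\cG$ are the translates by $-dg(x_v)$ of those for $\cF$, with the same ranks
and weights. By \eqref{delta}, it therefore suffices to prove
\begin{equation}\label{goal}
\sum_{x:\ (x,\xi_0)\in C(k_0)}\chi(\Psi(\cG_0)_x)=
\sum_{v}\ \sum_{Z:\ C_Z=C}\rk(Z)\,[F_v:k(u,w)]\,[k(u,\eta):k(\xi)],
\end{equation}
where $Z$ now runs over the essential components for $\cG$.

\subsection{}\label{perturb}
Let $q$ be a polynomial on $\dV$. For an essential component $Z=\xi_1+\varphi(\mG_a^m)$, put
$q_Z(\eta)=q(\xi_1+\varphi(\eta))$. We choose $q$ over $k$ so that, for each of the finitely many essential components, the
gradient $\nabla q_Z\colon\mA^m\to\mA^m$ is dominant. This is possible. Among the polynomials over $k_v$ of sufficiently large
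bounded degree, those for which $\nabla q_Z$ is quasi-finite at $0$ form an open subset. It contains a lift of
$\sum\eta_i^{p+1}$, so it contains every sufficiently general $k$-point.

Let $K'$ be as in \eqref{thick}. Define $\cG'\in\bD(V_{K'})$ by
\[
\widehat{\cG'}=\widehat\cG\otimes\cL(q/\eps).
\]
We shall apply \ref{index} to $\cG'$, which is liftable. The Fourier transform of $\cG_0$ is
$\zeta\mapsto\widehat\cG(\xi_0+t\zeta)$, and similarly for $\cG'_0$. The polynomial $(q(\xi_0+t\zeta)-q(\xi_0))/\eps$ in $\zeta$
has all its coefficients in the maximal ideal. So \eqref{commute} gives
\begin{equation}\label{same}
\Psi(\cG'_0)\simeq\Psi(\cG_0),
\end{equation}
and $\cG'$ satisfies (c). For an arc $a$ over an extension $\Omega$ of $K'$, the formulas \eqref{comp} and \eqref{hat} give
\begin{equation}\label{twostep}
\mu_a(\cG')\simeq\Psi(\mu^\flat_a(\cG)\otimes\cL(q/\eps)),
\end{equation}
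where $\Psi$ is taken over $\Omega^\flat$. The next two lemmas establish (a) and (b) for the set of thickenings of the elements
of $\cV(\cG)$.

\begin{lem}\label{types}
If $\mu_a(\cG')$ has a non-zero stalk at a point $\overline\xi$ that is generic over $k$, then $a$ has type $v'$ for some
$v\in\cV(\cG)$.
\end{lem}

We enlarge $\Omega$ whenever necessary. By \eqref{twostep}, $\overline\xi$ is the residue of an integral $\Omega^\flat$-point $\xi$
of the support of $\mu_a^\flat(\cG)$. The point $\xi$ is generic over $k$, and the valuation of $\Omega^\flat$ is trivial on the
algebraic closure of $k(\xi)$. Apply \ref{isog} to the coarse valuation. It provides $v\in\cV(\cG)$, an embedding of $k_v$ in this
trivially valued field, and a coset $Z$. We have $\xi=\xi_1+\varphi(\eta)$, and the residue $\overline\eta$ of $\eta$ is
algebraically independent over $k_v$.

For a Gauss vector $h$, the arc $a+th$ has coarse type $v$, and its residual point lies in the orbit of $e_1$. Translating once more
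and using \eqref{move}, we can write $a=a_1+tb$. Here $b$ is integral for the coarse valuation, and $a_1$ has coarse type $v$ and
residual point $e_1+h_2$, where $h_2$ is a Gauss vector over $k_v$ in $\Omega^\flat$. The complex $\cN=\mu^\flat_{a_1}(\cG)$ is a base
change of $\mu_v(\cG)$. It is thus defined over the algebraic closure of $k_v(h_2)$, which is trivially valued. By \ref{isog}(iii),
near $\overline\xi$ it extends to a locally constant complex on the integral model $\mA^m$ of $Z$. Now \eqref{transl} and
\eqref{twostep} show that
\[
\Psi\big(\cL(q_Z(\eta)/\eps+\varphi^*(b)\cdot\eta)\big)_{\overline\eta}\neq0.
\]

Suppose that $\eps\varphi^*(b)$ is not integral. Dividing by the largest coordinate of $\varphi^*(b)$, we write the phase as $f/s$,
with $s$ in the maximal ideal and $f$ reducing to a non-zero linear form. This contradicts \ref{kl}. So $\eps\varphi^*(b)$ is
integral. By \ref{kl} again, its residue is $-\nabla q_Z(\overline\eta)$, which is algebraically independent over $k_v$ by the choice
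of $q$. The vector $\eps\varphi^*(h_2+b)$ has the same residue. In particular $e_1+h_2+b$ is generic in $E_v$. By \eqref{move}, $a$ has
coarse type $v$ with this residual point. By \ref{thick}, it has type $v'$.

\begin{lem}\label{count}
For $v\in\cV(\cG)$, the support $\Sigma_{v'}$ of $\mu_{v'}(\cG')$ is finite, and
\[
\sum_\xi\chi(\mu_{v'}(\cG')_\xi)\,[F'_v:k(\xi)]=
\sum_{Z:\ C_Z=C}\rk(Z)\,[F_v:k(u,w)]\,[k(u,\eta):k(\xi)],
\]
where on the left $\xi$ runs over the points of $\Sigma_{v'}$ such that $(x_v,\xi)$ is generic in $C$.
\end{lem}

Let $\Omega$ be an algebraic closure of $\Omega_v(\eps,h)$. Give it a coarse valuation for which $(\eps,h)$ is a Gauss vector, and compose
with an $\eps$-adic valuation that is trivial on $\oF_v(h)$. Embed $K'$ in $\Omega$ as a valued field, and put $a=a_v+th/\eps$. This arc
has center $x_v$, coarse type $v$, and residual point $e+h/\eps$. The vector $\eps(w+\varphi^*(h/\eps))$ has residue
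$\overline w={}^t\varphi_0h$, which is algebraically independent over $\oF_v$. So $a$ has type $v'$. By \eqref{transl} and \eqref{twostep},
\[
\mu_a(\cG')\simeq\Psi\big(\mu_v(\cG)\otimes\cL((q(\xi)+h\cdot\xi)/\eps)\big).
\]
Apply \ref{phase} over the algebraic closure of $\oF_v(h)$. The support is contained in the set where $dq+h$ meets $\vc(\mu_v(\cG))$. This
set is finite, since $\vc(\mu_v(\cG))$ has dimension $n$ and $h$ is generic over $\oF_v$.

By \ref{isog}, a point $\xi$ in the sum on the left lies on a unique component $Z$ of the support of $\mu_v(\cG)$. We have $C_Z=C$, and
$\mu_v(\cG)$ is locally constant on $Z$ near $\xi$. Apply \ref{phase} on $Z$. The coordinate $\eta$ of $\xi$ satisfies
$\nabla q_Z(\eta)=-\overline w$. Conversely, every solution of this equation is generic in $Z$, and the Euler characteristic of the stalk
there is $\rk(Z)$ times the multiplicity of the solution. By \eqref{deg1}, these multiplicities add up to $[k(u,\eta):k(u,\overline w)]$.
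For each solution,
\[
[F'_v:k(\xi)]=[F'_v:k(u,\overline w)]\,[k(u,\overline w):k(u,\eta)]\,[k(u,\eta):k(\xi)],
\]
and the three factors do not depend on the solution. So $Z$ contributes $\rk(Z)\,[F'_v:k(u,\overline w)]\,[k(u,\eta):k(\xi)]$. We conclude
by \ref{samedeg}.

\subsection{}
The complex $\cG'$ thus satisfies the hypotheses of \eqref{hyp}. By \eqref{same} and \ref{count}, the formula \eqref{index1} for $\cG'$ is
\eqref{goal}. This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{arcs}}\label{Sarcs}

\subsection{}
The implication (ii)$\Rightarrow$(i) is \ref{incl}. Conversely, let $C$ be a component of $\vc(\cF)$ containing $(x,\xi)$. It has a positive
coefficient in the characteristic cycle of some perverse cohomology sheaf of $\cF$. By \ref{main}, that sheaf has a stable valuation $v$ and
an essential component $Z$ with $C_Z=C$. As $\mu_v$ is perverse exact, $Z$ lies in the support of $\cN=\mu_v(\cF)$. By \ref{isog}, it is a
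component of this support.

Let $\kappa$ be an algebraic closure of the function field of $Z$, and $\xi'\in Z(\kappa)$ the generic point. The costalk of $\cN_\kappa$ at
$\xi'$ is non-zero. Choose coordinates near $x$, and a valuation of $\kappa$ for which $(x_v,\xi')$ is integral with residue $(x,\xi)$.

On $\mA^n_\kappa\times\dV$, with coordinates $(b,\zeta)$, put $\cM=\cN(\zeta)\otimes\cL(b\cdot\zeta)$ and $\cA=\cL(-b\cdot\xi')$. The direct image
with compact support of $\cL(b\cdot(\xi'-\zeta))$ on $\dV$ is a shifted skyscraper sheaf at $\xi'$. By adjunction, the direct image of
$\cA\otimes\cM$ on $\dV$ is the costalk of $\cN_\kappa$, placed at $\xi'$. Its nearby cycles at $\xi$ are therefore non-zero. Apply proper base
change and \ref{spread}(ii), with $Y=\mP^n_{\co_\kappa}$ and $U=\mA^n_\kappa$. We obtain a vector $b$ in a valued extension $\kappa_1$ of $\kappa$
such that
\[
\Psi(\cN\otimes\cL(b\cdot\zeta))_\xi\neq0.
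\]
Extend $\Omega_v$ so that its residue field becomes $\kappa_1$, lift $b$, and compose with the valuation of $\kappa_1$. By \eqref{transl} and
\eqref{comp}, the arc $a=a_v+tb$ has center $x$ and satisfies $\mu_{a,t}(\cF)_\xi\neq0$.

\subsection{}
It remains to pass to a formal arc. Put $Y=X\times\Spec\,k[t]$, and let $U$ be the open subset $t\neq0$. Let $P$ be the dilatation of $X\times Y$
along the diagonal section with thickness $(t)$. Apply \ref{spread}(i) to the pull-back of $\cF$.

The arc $(a,t)$ lifts to an open subset $Y''\subset Y'$ over which we have a ULA extension. Consider the points of $Y''$ above $(x,0)$ at which the
Fourier transform of the fiber of this extension has a non-zero stalk at $\xi$. They form a non-empty constructible set, which contains a $k$-point.
Take a curve through this point that meets the inverse image of $U$, normalize it, and complete. We obtain an arc over $k[[\pi]]$ whose
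microlocalization has a non-zero stalk at $\xi$. After rescaling $\pi$, we have $t\equiv\pi^r$ modulo $\pi^{r+1}$ for some $r\geq1$. Replacing $t$ by
$\pi^r$ does not change the microlocalization, and (ii) follows.

\section{The contribution of a trait}

\subsection{}
We now express the terms of \ref{main} in the language of \cite{as}. Let $v_0$ be a divisorial valuation of $k(X)$ centered on $X$, with uniformizer
$\pi$ and residue field $F$. Let $S\to X$ be the corresponding trait, with center $x$. For a rational number $r>0$, we obtain a complex
$\mu_{S,\pi^r}(\cF)$ over $\oF$. If $v_0$ comes from a divisor on $X$, this is the construction of \cite{as} Section 7, up to the sign in the Fourier
kernel.

\begin{prop}\label{trait}
Let $\cF\in\bD(X)$, and let $v$ be a stable valuation for which $\mu_v(\cF)$ has an essential component. Suppose that the restriction $v_0$ of $v$ to
$k(X)$ is non-trivial.

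{\rm (i)} The valuation $v_0$ is divisorial. If $|t|_v=|\pi|_v^r$, the residue $\lambda$ of $t/\pi^r$ is transcendental over $F$. The varieties $C_Z$
attached to $v$ are those cones in $T^*X$, generated by components of the support $\Sigma$ of $\mu_{S,\pi^r}(\cF)$, that have dimension $n$.

{\rm (ii)} If $A_v=0$, the valuations with the same pair $(v_0,r)$ contribute in total
\[
r\sum_{\xi}\chi(\mu_{S,\pi^r}(\cF)_\xi)\,[F(\lambda):k(x,\lambda\xi)]\,[C_\xi]
\]
to $\CC(\cF)$. Here $\xi$ runs over the isolated points of $\Sigma$ for which the locus $C_\xi$ of $(x,\lambda\xi)$ has dimension $n$.
\end{prop}

(i) For $c\in k^\times$, the automorphism $t\mapsto ct$ extends to the valued field $K$. It permutes the finitely many stable valuations that have an
essential component. Since $k^\times$ is divisible, it fixes their restrictions to $k(X)(t)$. Let $v_1$ be the restriction of $v$. If
$f=\sum f_it^i\in k(X)[t]$, each $f_it^i$ is a $k$-linear combination of the $f(ct)$. Hence $|f|_{v_1}=\max|f_it^i|_{v_1}$. Write $r=r_1/r_2$ in lowest
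terms. Then the residue field of $v_1$ is $F_1=F(\lambda^{r_2})$, with $\lambda$ transcendental over $F$. So $\td F=n-1$, and $v_0$ is divisorial.
Finally, $\mu_v(\cF)$ is the image of $\mu_{S,\pi^r}(\cF)$ under the homothety of ratio $\lambda$.

(ii) The valuations in question are those above $v_1$, and they are conjugate. Lift a transcendence basis of $F_1$ to a family $z$. The local degree of
$k(X)(t)$ over $k(t,z)$ at $v_1$ is $r_1[F_1:k(z)]$. It is also the sum of the local degrees of $K(X)$ over $K(z)$ at these valuations. By the stability
theorem, $\sum_v[F_v:F_1]=r_1$. Therefore $\sum_v[F_v:k(x,\lambda\xi)]=r\,[F(\lambda):k(x,\lambda\xi)]$, as required.

\subsection{}
When $v_0$ comes from a divisor on $X$, the expression in \ref{trait}(ii) is of the form slope times rank times the line spanned by the characteristic
form, as in \cite{s17,cc}. Here are two terms of \ref{main} supported over a closed point.

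Let $\cF$ be the extension by zero of $\cL(f)$, where $f$ is a homogeneous rational function of degree $-d<0$ on $V$ such that $df\colon V\dashrightarrow\dV$
is dominant. Let $v$ be the type of $t^{1/(d+1)}e$, for a Gauss vector $e$. Then $v$ is stable, $A_v=0$ and $F_v=k(e)$. The specialization is
$\cL(df(e)\cdot h)$. Hence
\[
\CC_v(\cF)=(-1)^n\deg(df)\,[T^*_0V].
\]

Let $\cF$ be arbitrary, $x\in X(k)$, and $v$ the type of $x+th$. Then $A_v=T^*_xX$, and $\CC_v(\cF)$ is $[T^*_xX]$ times the signed generic rank of the Fourier
transform of Verdier's specialization at $x$. The other terms of \ref{main} are exactly the part of the multiplicity of $T^*_xX$ that this specialization misses.

\subsection{}\label{cusp}
We end with a term for which $A_v$ is not linear. Let $i\colon\mA^1\to\mA^2$ be given by $i(s)=(s^p,s^{p+1})$, and let $\cF=i_*\Lambda[1]$. Take a Gauss element
$u$, put $s=ut^{(p-1)/p^2}$, and let $v$ be the type of $i(s)+th$. We have
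\[
(i(s+t^{1/p}\sigma)-i(s))/t\equiv(\sigma^p,u^p\sigma)
\]
modulo the maximal ideal. So the specialization along $i(s)$ is $\Lambda[1]$ on the subgroup $\{(\sigma^p,u^p\sigma)\}$. Its Fourier transform has rank one on
the image $Z$ of $\varphi(\eta)=(-u^{p^2}\eta^p,\eta)$, and $w=h_2-u^ph_1^{1/p}$.

After scaling by powers of $t$, the functions $y_1$, $y_2$ and $y_2^p-y_1^{p+1}$ have residues $u^p$, $u^{p+1}$ and $w^p$. As $K(y_1,y_2)$ has degree $p$ over
$K(y_1,y_2^p-y_1^{p+1})$, we get $F_v=k(u,w^p)$. Thus $C_Z=T^*_0\mA^2$, and
\[
\delta(v,Z)=[k(u,w^p):k(u,w)]\cdot[k(u,\eta):k(u^{p^2},\eta)]=p^{-1}\cdot p^2=p.
\]
This agrees with \eqref{milnor}, since $\xi_1s^p+\xi_2s^{p+1}$ has Milnor number $p$ when $\xi_2\neq0$. All terms are effective here. So this single valuation
accounts for the whole multiplicity of $T^*_0\mA^2$, and neither the finite supports nor Verdier's specialization contribute to it.

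\end{document}
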